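\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\ms}{\mathbb{S}}
\newcommand{\mh}{\mathbb{H}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\begin{document}
\title{Total Q-curvature of complete manifolds with arbitrary ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete non-compact four-manifold with non-negative scalar curvature satisfies $\int Q^+\leq 8\pi^2+\int Q^-$. Neither conformal flatness, nor a condition on the ends, nor a sign of $Q$ is assumed. The bound improves with the Yamabe constant and the number of ends, and total Q-curvature $8\pi^2$ forces the manifold to be conformal to $\mr^4$. No such bound exists in any even dimension $n\geq 6$. For conformal metrics on $\mr^n$, we remove the finiteness of total Q-curvature from the two-sided estimates of M. Li. We also prove the remaining volume comparison conjecture of Li and Wei.
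\end{abstract}
\maketitle

\section{Introduction}

By the theorems of Cohn-Vossen \cite{CV} and Huber \cite{Hu}, if the negative part of the Gaussian curvature of a complete open surface is integrable, then so is the positive part, and
$$\int_MK_g\ud v_g\leq 2\pi\chi(M)\leq 2\pi.$$
The hypothesis is one-sided, and nothing is required of the ends. This paper asks how much of this statement survives for Branson's Q-curvature.

In dimension four,
$$Q_g=-\frac16\left(\Delta_gR_g-R_g^2+3|Ric_g|^2\right),$$
and $Q_{e^{2w}g}e^{4w}=Q_g+P_gw$, where $P_g=\Delta_g^2-\dv_g((\frac23R_gg-2Ric_g)d)$ is the Paneitz operator. For $g=e^{2u}|dx|^2$ on a domain of $\mr^n$, with $n$ even, the Q-curvature is given by
\begin{equation}\label{Qflat}
(-\Delta)^{\frac n2}u=Qe^{nu}.
\end{equation}
We put $c_n=\frac12(n-1)!|\ms^n|$, so that $c_4=8\pi^2$. All metrics are smooth, $Q^\pm=\max\{\pm Q,0\}$, and ``near infinity'' refers to the complement of some compact set. Finite total Q-curvature means $\int|Q|\ud v_g<\infty$.

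The upper bound in the next theorem is due to Chang, Qing and Yang \cite{CQY}, Fang \cite{Fa} and Ndiaye and Xiao \cite{NX}. The lower bounds are due to M. Li.

\begin{theorem}[{\cite[Theorem 1.2]{Li}}]\label{thm:Li}
Let $n\geq4$ be even, and let $g=e^{2u}|dx|^2$ be a complete metric on $\mr^n$ with finite total Q-curvature and $R_g\geq0$ near infinity. Then
$$0\leq\int_{\mr^n}Qe^{nu}\ud x\leq c_n.$$
If $R_g\geq C|x|^{-p}$ near infinity with $C>0$ and $p\geq 0$, the integral is also at least $(1-\frac p2)c_n$.
\end{theorem}

Versions for four-manifolds with finitely many conformally flat simple ends are proved in \cite{CQY2} and \cite[Theorem 1.3]{Li}. Conformal metrics on domains of a closed four-manifold are treated by Ma and Qing \cite{MQ} and Tang \cite{Tang}. All these works start from a background metric that is regular at the ends. For general complete four-manifolds, Jiang, Li and Wang \cite{JLW} proved Bonnet--Myers theorems under positive lower bounds for $Q_g$ or $Q_g/R_g$, and Li \cite{Li2} studied the fundamental group when $Q_g\geq0$ and $R_g\geq0$.

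Our main theorem uses no background metric and no sign of $Q_g$. For an open set $U\subset M^4$, define the Yamabe constant
$$Y(U):=\inf_{0\neq\xi\in C_c^\infty(U)}\frac{\int(6|\nabla\xi|^2+R_g\xi^2)\ud v_g}{(\int\xi^4\ud v_g)^{1/2}}.$$
Then $Y(M)\leq Y(U)\leq Y(\ms^4)=8\sqrt6\pi$, the last inequality being Aubin's \cite{Au}. Note that $Y(M)\geq0$ if $R_g\geq0$ everywhere, or if $M$ is conformal to a domain of $\ms^4$.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a complete, connected, non-compact four-manifold with $R_g\geq0$ near infinity and $\int_MQ_g^-\ud v_g<\infty$. Then $g$ has finite total Q-curvature. If moreover $Y(M)\geq0$, the following hold.
\begin{enumerate}
\item Let $E_1,\dots,E_k$ be distinct unbounded components of the complement of a compact set. Then
\begin{equation}\label{main}
\int_MQ_g\ud v_g\leq\frac{Y(M)^2}{24}-\sum_{i=1}^k\frac{Y(E_i)^2}{48}\leq\frac{2-k}{48}\,Y(M)^2 .
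\end{equation}
In particular, the integral is non-positive if $M$ has at least two ends.
\item One always has
$$\int_MQ_g\ud v_g\leq8\pi^2,$$
and equality implies that $(M,g)$ is conformally diffeomorphic to $\mr^4$.
\end{enumerate}
\end{theorem}

For closed manifolds, \eqref{main} with $k=0$ is Gursky's inequality \cite{Gu}. The constants are optimal for every $k$: a conformal metric on $\ms^4$ minus $k$ points with cylindrical ends has total Q-curvature $8\pi^2(2-k)$. The condition $Y(M)\geq0$ cannot be dropped. Indeed, a closed hyperbolic manifold $X$ minus a point, with a cylindrical end, has total Q-curvature $8\pi^2(\chi(X)-1)$.

\begin{remark}
Suppose that $R_g\geq0$, $Q_g\geq0$ and $Q_g\not\equiv0$. Applied to the universal cover, Theorem \ref{thm:main} shows that the cover has one end and that $|\pi_1(M)|\int_MQ_g\ud v_g\leq8\pi^2$. This special class is the subject of \cite{Li2}, and we claim no priority for these consequences.
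\end{remark}

\begin{remark}
Theorem \ref{thm:main} is an upper bound only. The lower bound of Theorem \ref{thm:Li} is false in this generality, since $Q_g=-\frac12|Ric_g|^2$ when $R_g\equiv0$. We do not obtain a Chern--Gauss--Bonnet formula for arbitrary ends.
\end{remark}

On $\mr^n$, both sides of Theorem \ref{thm:Li} extend to metrics with no integrability assumption.

\begin{theorem}\label{thm:Rn}
Let $n\geq4$ be even, and let $g=e^{2u}|dx|^2$ be any conformal metric on $\mr^n$ with $R_g\geq0$ near infinity. Set $\alpha(r):=c_n^{-1}\int_{B_r(0)}Qe^{nu}\ud x$. As $r\to\infty$:
\begin{enumerate}
\item $\limsup\alpha(r)\geq0$ and $\liminf\alpha(r)\leq2$;
\item if $g$ is complete, then $\liminf\alpha(r)\leq1$;
\item if $R_g\geq C|x|^{-p}$ near infinity with $C>0$, then $\limsup\alpha(r)\geq1-\frac p2$.
\end{enumerate}
Consequently, if one of $Q^+e^{nu}$ and $Q^-e^{nu}$ is integrable, then so is the other.
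\end{theorem}

For arbitrary ends, however, four is the only even dimension $n\geq 4$ in which an upper bound holds.

\begin{theorem}\label{thm:example}
Let $n\geq6$ be even and $0<\Lambda\leq\infty$. There is a complete metric $g$ on $\ms^n\setminus\ms^2$, conformal to the round one, with $R_g>0$, $Q_g\geq0$ and $\int Q_g\ud v_g=\Lambda$.
\end{theorem}

Finally we consider volumes. A metric $e^{2u}|dx|^2$ on $\mr^n$ with finite total Q-curvature is called normal if
\begin{equation}\label{normal}
u(x)=\frac1{c_n}\int_{\mr^n}\log\frac{|y|}{|x-y|}Q(y)e^{nu(y)}\ud y+C.
\end{equation}
Li and Wei \cite[Conjecture 1]{LW} conjectured that finite total Q-curvature, $Q\leq(n-1)!$ and $R_g\geq0$ near infinity force the volume to be at least $|\ms^n|$. They proved this for radial metrics, and obtained the bound $|\ms^n|/2$ in general; see \cite{GH} for radial singular metrics. In \cite{Li}, their dual Conjecture 2 is settled, and Conjecture 1 is proved when $R_g$ is bounded from above. We prove a stronger form of it.

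\begin{theorem}\label{thm:Bol}
Let $n\geq4$ be even, and let $g=e^{2u}|dx|^2$ on $\mr^n$ satisfy $Q\leq(n-1)!$. Assume either that $g$ is normal, or that $R_g\geq0$ near infinity. Then
$$\int_{\mr^n}e^{nu}\ud x\geq|\ms^n|.$$
Equality holds exactly when $u=\log\frac{2\lambda}{\lambda^2+|x-x_0|^2}$ with $\lambda>0$ and $x_0\in\mr^n$.
\end{theorem}

The paper is organized as follows. In Section \ref{sec:est} we compare $g$ with a conformal metric that is scalar-flat near infinity, and obtain an inequality with one non-negative term for each end. In Section \ref{sec:ends} we bound these terms sharply from below and prove Theorem \ref{thm:main}. Theorems \ref{thm:Rn} and \ref{thm:example} are proved in Section \ref{sec:higher}, and Theorem \ref{thm:Bol} in Section \ref{sec:vol}.

\section{Some estimates for the conformal Laplacian}\label{sec:est}

In this section and the next, $(M,g)$ is complete, connected and non-compact of dimension four, $R_g\geq0$ near infinity, and $Q^-$ is integrable. We omit $\ud v_g$ and write
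$$J=\frac{R_g}6,\quad A=\frac12(Ric_g-Jg),\quad L=-\Delta+J,\quad q(\xi)=\int\left(|\nabla\xi|^2+J\xi^2\right).$$
For a positive function $\varphi=e^w$, let $\cB$ be the trace-free part of $A-\nabla^2w+dw\otimes dw$, and set
\begin{gather*}
K=\frac{L\varphi}{\varphi}=J-\Delta w-|\nabla w|^2,\qquad S=J+|\nabla w|^2,\\
X=\nabla S+4\cB\nabla w-(K+2S)\nabla w.
\end{gather*}
On closed manifolds, the idea of estimating $\int Q$ in a well-chosen conformal metric is Gursky's \cite{Gu}, and the scalar-flat choice was used by Hang and Yang \cite{HY}. Our task is to control the flux of $X$ at infinity. We do so with weights depending on $w$.

\begin{lemma}\label{lem:id}
One has
\begin{equation}\label{id1}
Q+2|\cB|^2=\tfrac32K^2-\dv X.
\end{equation}
For a smooth function $\chi=\chi(w)$, one has
\begin{equation}\label{id2}
\chi Q+I_\chi=\tfrac32\chi K^2+\chi'KJ-\dv Z_\chi,
\end{equation}
where $Z_\chi=\chi X-\chi'S\nabla w$ and
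$$I_\chi=2\chi|\cB|^2-4\chi'\cB(\nabla w,\nabla w)+\chi'S^2+\chi''S|\nabla w|^2.$$
\end{lemma}

\begin{proof}
We have $Q=-\Delta J+\frac32J^2-2|A-\frac J4g|^2$. The Schouten tensor of $e^{2w}g$ is
$$\cB+\tfrac K4g=A-\nabla^2w+dw\otimes dw-\tfrac12|\nabla w|^2g.$$
Computing $Q_{e^{2w}g}e^{4w}$ from this formula, and also from the Paneitz operator, gives
$$-\dv(\nabla K-2K\nabla w)+\tfrac32K^2-2|\cB|^2=Q+\Delta^2w+\dv(4A\nabla w-2J\nabla w).$$
Substituting $K+\Delta w=J-|\nabla w|^2$ and
$$4A\nabla w=4\cB\nabla w+K\nabla w+2\nabla|\nabla w|^2-2|\nabla w|^2\nabla w,$$
we obtain \eqref{id1}. Since $\Delta w=S-K-2|\nabla w|^2$,
\begin{align*}
\nabla\chi\cdot X-\dv(S\nabla\chi)
&=-S\Delta\chi+4\chi'\cB(\nabla w,\nabla w)-\chi'(K+2S)|\nabla w|^2\\
&=-\chi'S^2+\chi'KJ-\chi''S|\nabla w|^2+4\chi'\cB(\nabla w,\nabla w).
\end{align*}
Multiplying \eqref{id1} by $\chi$ now gives \eqref{id2}.
\end{proof}

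\begin{lemma}\label{lem:pos}
Suppose that $\chi>0$ and $\chi'\geq0$. At points where $J\geq0$, for $0<\delta\leq1$,
\begin{equation}\label{Ilower}
I_\chi\geq2(1-\delta)\chi|\cB|^2+\chi'S^2+\Big(\chi''-\frac{3\chi'^2}{2\delta\chi}\Big)S|\nabla w|^2.
\end{equation}
In particular, $I_\chi\geq0$ at such points if $\chi=U^{-2}$ with $U>0$, $U'\leq0$ and $U'+U''\leq0$.
\end{lemma}

\begin{proof}
As $\cB$ is trace-free, $|\cB(\nabla w,\nabla w)|\leq\frac{\sqrt3}2|\cB||\nabla w|^2$. Hence
$$4\chi'|\cB(\nabla w,\nabla w)|\leq2\delta\chi|\cB|^2+\frac{3\chi'^2}{2\delta\chi}|\nabla w|^4,$$
and \eqref{Ilower} follows from $|\nabla w|^2\leq S$. For $\chi=U^{-2}$ and $\delta=1$, the right side of \eqref{Ilower} equals
$$2U^{-3}S\left(-U'S-U''|\nabla w|^2\right)\geq-2U^{-3}U'S\left(S-|\nabla w|^2\right)\geq0.\qedhere$$
\end{proof}

The conditions on $U$ are linear, and $U=e^{-w}$ satisfies them. We can therefore make the weight decay like $\varphi^2$ without losing positivity. This is exactly the decay that an $L^2$ estimate can absorb.

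We now construct $\varphi$. Fix non-negative $V,V_0\in C_c^\infty(M)$ with $V\not\equiv0$, such that $q(\xi)+\int V_0\xi^2\geq0$ on $C_c^\infty(M)$. Any $V_0\geq J^-$ will do, and we take $V_0=0$ if $Y(M)\geq0$. Set
$$\lambda:=\inf_{\xi\in C_c^\infty(M)}\frac{q(\xi)+\int V_0\xi^2}{\int V\xi^2}\geq0.$$
Fix $x_0\in M$. By completeness, there are $\eta_j\in C_c^\infty(M)$ with $0\leq\eta_j\leq1$, $\eta_j=1$ on the geodesic ball $B_j(x_0)$, and $|\nabla\eta_j|^2\leq\frac1{2j}$. Let $\Omega_j$ be the component of $\{\eta_j>0\}$ containing $x_0$. Let $H_j$ be the completion of $C_c^\infty(\Omega_j)$ with respect to
$$q_j(\xi)=q(\xi)+\int\left(V_0+j^{-1}\eta_j^{-2}\right)\xi^2.$$

\begin{lemma}\label{lem:approx}
Along a subsequence, there are numbers $\lambda_j\to\lambda$ and positive functions $\varphi_j\in H_j\cap C^\infty(\Omega_j)$ with
$$(L+V_0+j^{-1}\eta_j^{-2})\varphi_j=\lambda_jV\varphi_j,$$
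which converge in $C^\infty_{loc}(M)$ to a positive solution $\varphi$ of $(L+V_0)\varphi=\lambda V\varphi$. Moreover,
\begin{equation}\label{agmon}
\int_{\Omega_j}\varphi_j^2\eta_j^{-4}\leq Cj,\qquad|\nabla^m\log\varphi_j|\leq C_j\eta_j^{-m}\quad(m=1,2),
\end{equation}
where $C$ does not depend on $j$.
\end{lemma}

\begin{proof}
Take $j$ so large that $\eta_j=1$ on $\operatorname{supp}V\subset\Omega_j$. We have $q_j(\xi)\geq j^{-1}\int\eta_j^{-2}\xi^2$, and $J$ is bounded on $\Omega_j$. So $q_j$ is equivalent to $\int(|\nabla\xi|^2+\eta_j^{-2}\xi^2)$. By Rellich's theorem, $\lambda_j=\inf q_j(\xi)/\int V\xi^2$ is attained by a positive smooth function $\varphi_j$, which we normalize by $\varphi_j(x_0)=1$. Clearly $\lambda_j\geq\lambda$, and fixed test functions show that $\lambda_j\to\lambda$. Harnack's inequality and Schauder estimates give the convergence. The same estimates on balls of radius comparable to $\eta_j(x)$, rescaled to unit size, give the second bound in \eqref{agmon}.

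For the first bound, let $\theta=(\eta_j+\tau)^{-1}$ with $\tau>0$. Then $|\nabla\theta|^2\leq\frac1{2j}\eta_j^{-2}\theta^2$. Testing the equation with $\theta^2\varphi_j$ yields
$$\frac1j\int\eta_j^{-2}\theta^2\varphi_j^2\leq q_j(\theta\varphi_j)=\lambda_j\int V\theta^2\varphi_j^2+\int\varphi_j^2|\nabla\theta|^2\leq C+\frac1{2j}\int\eta_j^{-2}\theta^2\varphi_j^2.$$
Absorb the last term and let $\tau\to0$.
\end{proof}

From now on $w,K,S,\cB,X$ refer to this $\varphi$, unless stated otherwise. Thus $K=\lambda V-V_0$. Let $D$ be a compact smooth domain containing $\{J<0\}$ and the supports of $V$ and $V_0$, such that $M\setminus D$ has no bounded component. The finitely many components of $M\setminus D$ will be called ends.

Multiply $\varphi$ and all $\varphi_j$ by one constant so that $\varphi>1$ on $D$, and put $t=-w$. Choose $\vartheta_0\in C_c^\infty(\{\varphi>1\})$ with $0\leq\vartheta_0\leq1$ and $\vartheta_0=1$ near $D$. For an end $E$, let $\vartheta_E=(1-\vartheta_0)1_E$ and
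$$b(E):=\limsup_{T\to\infty}\frac1T\int_{E\cap\{0\leq t\leq T\}}S^2.$$

\begin{prop}\label{prop:upper}
The Q-curvature is integrable, and
$$\int_MQ+2\int_M|\cB|^2+\sum_Eb(E)\leq\frac32\int_MK^2.$$
\end{prop}

\begin{proof}
Fix an end $E$ and write $\vartheta=\vartheta_E$. We first show that
\begin{equation}\label{local}
\int\vartheta\left(Q+2|\cB|^2\right)+b(E)\leq\int\nabla\vartheta\cdot X.
\end{equation}
The right side is finite, since $\nabla\vartheta$ has compact support.

\emph{Step 1: the weights.} Fix $0<\delta<1$. Let $\kappa>0$ be a smooth function on $\mr$ with integral one, such that $\kappa\geq1-\delta$ on $[0,1]$ and $\kappa(s)$ is a constant multiple of $e^{-|s|}$ for large $|s|$. Set
$$\chi(w)=\int_{-w/T}^\infty\kappa(s)\ud s.$$
Then $0<\chi<1$, $0<\chi'\leq C_\delta\chi/T$ and $|\chi''|\leq C_\delta\chi'/T$. For large $T$, the function $U=\chi^{-1/2}$ therefore satisfies $-U\leq U'\leq0$ and $U'+U''\leq0$. So does $U+\epsilon e^{-w}$ for every $\epsilon>0$. Hence $\chi_\epsilon=(U+\epsilon e^{-w})^{-2}$ satisfies the hypothesis of the last assertion of Lemma \ref{lem:pos}, and
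$$\chi_\epsilon\leq\min\{1,\epsilon^{-2}e^{2w}\},\qquad0\leq\chi_\epsilon'\leq2\chi_\epsilon.$$

\emph{Step 2: integration on $\Omega_j$.} In this step all quantities are computed from $\varphi_j$. On $E\cap\Omega_j$ we have $K=-j^{-1}\eta_j^{-2}$, so $\chi_\epsilon'KJ\leq0$. Let $\zeta_\tau=\zeta(\eta_j/\tau)$, where $\zeta$ increases smoothly from $0$ on $(-\infty,1]$ to $1$ on $[2,\infty)$. Multiply \eqref{id2}, with weight $\chi_\epsilon$, by $\vartheta\zeta_\tau$ and integrate over $\Omega_j$. By \eqref{agmon}, $|Z_{\chi_\epsilon}|\leq C_j\epsilon^{-2}\varphi_j^2\eta_j^{-3}$, and so
$$\int|\nabla\zeta_\tau||Z_{\chi_\epsilon}|\leq C_j\epsilon^{-2}\int_{\{\eta_j\leq2\tau\}}\varphi_j^2\eta_j^{-4}\to0\quad\text{as }\tau\to0.$$
Also, $\int_{E\cap\Omega_j}\chi_\epsilon K^2\leq C\epsilon^{-2}j^{-1}$ by \eqref{agmon}. Therefore
$$\int_{\Omega_j}\vartheta\left(\chi_\epsilon Q+I_{\chi_\epsilon}\right)\leq\frac C{\epsilon^2j}+\int\nabla\vartheta\cdot Z_{\chi_\epsilon}.$$

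\emph{Step 3: the limits.} The integrand on the left is at least $-Q^-$. We may thus apply Fatou's lemma, first as $j\to\infty$ and then as $\epsilon\to0$. For the limit function $\varphi$, this gives
$$\int\vartheta\left(\chi Q+I_\chi\right)\leq\int\nabla\vartheta\cdot Z_\chi.$$
By \eqref{Ilower}, with a new constant $C_\delta$,
$$I_\chi\geq2(1-\delta)\chi|\cB|^2+(1-C_\delta/T)\chi'S^2\quad\text{on }E.$$
On $E\cap\{0\leq t\leq T\}$ we have $\vartheta=1$ and $\chi'\geq(1-\delta)/T$. As $T\to\infty$, locally uniformly on $M$, we have $\chi'(w)\to0$ and $\chi(w)\to c:=\int_0^\infty\kappa\in[1-\delta,1]$. Fatou's lemma now gives
$$c\int\vartheta\left(Q+2(1-\delta)|\cB|^2\right)+(1-\delta)b(E)\leq c\int\nabla\vartheta\cdot X.$$
Letting $\delta\to0$ proves \eqref{local}. In particular, $Q^+$ is integrable on $E$.

Finally, \eqref{id1} gives
$$\int\vartheta_0\left(Q+2|\cB|^2\right)=\frac32\int_MK^2+\int\nabla\vartheta_0\cdot X.$$
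Add this to \eqref{local} for all ends. The flux terms cancel, because $\vartheta_0+\sum_E\vartheta_E=1$.
\end{proof}

\section{Ends and the Yamabe constant}\label{sec:ends}

The aim of this section is the following estimate. It is an equality for a round cylindrical end.

\begin{prop}\label{prop:end}
Every end satisfies $b(E)\geq Y(E)^2/48$.
\end{prop}

Since $J\geq0$ on $E$, we have $y:=Y(E)/6\geq0$, and we may assume that $y>0$. We must show that $b(E)\geq\frac34y^2$. Until this is done, all integrals are over $E$.

Let $H(E)$ be the completion of $C_c^\infty(E)$ with respect to $q$. Its elements satisfy $y\|\xi\|_4^2\leq q(\xi)$. Testing the equation for $\varphi_j$ with $\vartheta_E^2\varphi_j$ gives
$$q(\vartheta_E\varphi_j)\leq\int\varphi_j^2|\nabla\vartheta_E|^2\leq C.$$
Thus $\vartheta_E\varphi\in H(E)$. In particular, $\varphi^4$ and $\varphi^2S=J\varphi^2+|\nabla\varphi|^2$ are integrable on $E$. Since $L\varphi=0$ on $E$, we have $q(\varphi,\psi)=0$ for all $\psi\in H(E)$.

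Call a function $\xi$ on $E$ \emph{admissible} if it is of one of two types:
\begin{itemize}
\item[(a)] $\xi=\Xi(t)$, with $\Xi$ bounded, Lipschitz and zero on $(-\infty,0]$;
\item[(b)] $\xi$ is Lipschitz, vanishes near $\partial E$, and $\nabla\xi$ has compact support.
\end{itemize}
Then $\varphi\xi\in H(E)$. This is clear in case (b). In case (a), $\varphi\xi=F(\varphi)$ with $F$ Lipschitz and $F(0)=0$, and $F(\varphi)-F(\vartheta_E\varphi)$ has compact support in $E$. The square of an admissible function is admissible, so $q(\varphi,\varphi\xi^2)=0$, and hence
\begin{equation}\label{sob}
y\|\varphi\xi\|_4^2\leq q(\varphi\xi)=\int\varphi^2|\nabla\xi|^2.
\end{equation}

Completeness enters through the next lemma.

\begin{lemma}\label{lem:complete}
For every $\delta>0$, one has $\int_E\varphi^{-\delta}=\infty$.
\end{lemma}

\begin{proof}
Suppose that the integral is finite. Let $d$ be the distance to $D$, and set $v(\rho)=\int_{\{d\geq\rho\}}\varphi^4$ for $\rho\geq1$. For $\ell>0$, the function $\min\{1,(d-\rho)^+/\ell\}$ is admissible, since $g$ is complete. With $m=4+\delta$, inequality \eqref{sob} and H\"older's inequality give
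$$y\,v(\rho+\ell)^{1/2}\leq\ell^{-2}\int_{\{d\geq\rho\}}\varphi^2\leq\ell^{-2}\Big(\int\varphi^{-\delta}\Big)^{2/m}v(\rho)^{1-2/m}.$$
Thus $v(\rho+\ell)\leq C\ell^{-4}v(\rho)^\gamma$ with $\gamma=2-4/m>1$. By Stampacchia's iteration lemma \cite[Lemme 4.1]{St}, such a non-increasing function vanishes for large $\rho$. This is impossible, because $E$ is unbounded.
\end{proof}

Since $\varphi\in L^4(E)$, the lemma shows that $t$ is unbounded above on $E$. So we can define, for $\tau\geq0$,
$$P(\tau):=\int_{\{t>\tau\}}\varphi^2S\in(0,\infty),\qquad r(\tau):=\int_0^\tau\frac{\ud s}{P(s)}.$$
We put $r(\tau)=0$ for $\tau<0$, and also write $r$ for the function $r(t)$ on $E$.

\begin{lemma}\label{lem:r}
\begin{enumerate}
\item One has $r(\tau)P(\tau)\leq1$, and hence $(\log r)'\geq1$ almost everywhere on $(0,\infty)$.
\item If $\xi_0$ is Lipschitz on $[0,\infty)$, eventually constant and $\xi_0(0)=0$, then for every $r_0>0$,
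\begin{equation}\label{sobr}
y\|\varphi\,\xi_0(r/r_0)\|_4^2\leq\frac1{r_0}\int_0^\infty\xi_0'(x)^2\ud x.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta\geq0$ be a bounded Borel function with compact support in $[0,\infty)$, and let $\Xi(\tau)=\int_0^\tau\theta$. The identity $q(\varphi,\varphi\Xi(t))=0$ and Fubini's theorem give
\begin{equation}\label{coarea}
\int\theta(t)|\nabla\varphi|^2=\int\Xi(t)\varphi^2S=\int_0^\infty\theta(\tau)P(\tau)\ud\tau.
\end{equation}
As $\varphi^2S\geq|\nabla\varphi|^2$, it follows that $P(\tau_1)-P(\tau_2)\geq\int_{\tau_1}^{\tau_2}P$ for $\tau_1<\tau_2$. So $e^\tau P(\tau)$ is non-increasing, and
$$r(\tau)\leq P(\tau)^{-1}\int_0^\tau e^{s-\tau}\ud s\leq P(\tau)^{-1}.$$
This proves (1). In particular $r(\tau)\to\infty$, so $\xi_0(r/r_0)$ is admissible. By \eqref{coarea},
$$\int\varphi^2|\nabla\xi_0(r/r_0)|^2=\frac1{r_0^2}\int_0^\infty\xi_0'(r/r_0)^2\,r'\,\ud\tau=\frac1{r_0}\int_0^\infty\xi_0'(x)^2\ud x.$$
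Now (2) follows from \eqref{sob}.
\end{proof}

\medskip\noindent{\bf Proof of Proposition \ref{prop:end}:}
Suppose that $b(E)<\frac34y^2$. For $N>1$, set
$$\xi_0(x)=\frac{\min\{x,N\}}{1+\min\{x,N\}},\qquad\zeta_0(x)=\frac{x\,1_{[1/N,N]}(x)}{(1+x)^2},\qquad z=\int_{1/N}^N\frac{x\,\ud x}{(1+x)^4}.$$
Then $\int_0^\infty\xi_0'^2\leq\frac13$ and
$$\int_0^\infty\zeta_0\xi_0^2\,\frac{\ud x}{x^2}=\int_0^\infty\zeta_0^2\,\frac{\ud x}x=z.$$
Since $z\to\frac16$ as $N\to\infty$, we can fix $N$ with $9zy^2>2b(E)$.

By the Cauchy--Schwarz inequality and \eqref{sobr},
\begin{equation}\label{key}
y\int(\zeta_0\xi_0^2)(r/r_0)\,\varphi^2S\leq\frac1{3r_0}\|\zeta_0(r/r_0)S\|_2.
\end{equation}
We integrate \eqref{key} with respect to $\ud r_0$ over $[1,Nr(T)]$, for large $T$. At points where $N\leq r\leq r(T)$, the integral of $(\zeta_0\xi_0^2)(r/r_0)$ equals $zr$. Moreover,
$$\int_{\{0<t\leq T\}}r\varphi^2S=\int_0^Tr'(\tau)\left(P(\tau)-P(T)\right)\ud\tau=T-r(T)P(T)\geq T-1,$$
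and the set $\{r<N\}$ contributes at most $NP(0)$ to this integral. So the left side of \eqref{key} integrates to at least $yz(T-C)$.

On the right side, only points with $0<r\leq N^2r(T)$ occur. By Lemma \ref{lem:r}(1), these satisfy $0<t\leq T+2\log N$. The Cauchy--Schwarz inequality for the measure $\ud r_0/r_0$ therefore gives
$$yz(T-C)\leq\frac13\big(\log(Nr(T))\big)^{1/2}\Big(z\int_{\{0\leq t\leq T+2\log N\}}S^2\Big)^{1/2}.$$
That is,
$$9zy^2(T-C)^2\leq\left(b(E)+o(1)\right)T\log(Nr(T)).$$
By the choice of $N$, there is $\delta>0$ such that $r(T)\geq e^{(2+\delta)T}$ for all large $T$.

Now apply \eqref{sobr} with $\min\{x,1\}$ in place of $\xi_0$, and with $r_0=r(T)$. We get
$$\int_{\{t\geq T\}}\varphi^4\leq y^{-2}e^{-(4+2\delta)T}.$$
Hence $\int\varphi^{-\delta}=\int\varphi^4e^{(4+\delta)t}<\infty$, which contradicts Lemma \ref{lem:complete}.\qed

\medskip\noindent{\bf Proof of Theorem \ref{thm:main}:}
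The integrability of $Q$ is part of Proposition \ref{prop:upper}. Assume that $Y(M)\geq0$, so that $V_0=0$. Given $\xi\in C_c^\infty(M)$ with $\|\xi\|_4=1$, take $V=\xi^2$. Then $0\leq\lambda\leq q(\xi)$ and $\int K^2=\lambda^2$. Choose $D$ to contain the compact set in (1). Each $E_i$ then contains an end, whose Yamabe constant is at least $Y(E_i)\geq0$. Propositions \ref{prop:upper} and \ref{prop:end} give
\begin{equation}\label{final}
\int_MQ+2\int_M|\cB|^2+\sum_{i=1}^k\frac{Y(E_i)^2}{48}\leq\frac32q(\xi)^2.
\end{equation}
Letting $q(\xi)\to Y(M)/6$ proves (1). Taking $k=1$ gives $\int_MQ\leq Y(M)^2/48\leq8\pi^2$.

Suppose that $\int_MQ=8\pi^2$. Then $Y(M)=Y(\ms^4)$, and $M$ has exactly one end. Let $G_p=G(\cdot,p)$ be the minimal positive Green's function of $L$, which exists because $Y(M)>0$. The solutions in Lemma \ref{lem:approx} satisfy
$$\varphi=\lambda\int_M G(\cdot,x)V(x)\varphi(x)\ud v_g(x).$$
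Indeed, the inequality $\leq$ follows from the comparison principle for $\varphi_j$, and $\geq$ follows from the minimality of $G$.

Fix $p\in M$. Every ball has Yamabe constant $Y(\ms^4)$, so there are $\xi_i\in C_c^\infty(B_{1/i}(p))$ with $\|\xi_i\|_4=1$ and $q(\xi_i)\to Y(\ms^4)/6$. After multiplication by constants, the corresponding solutions converge to $G_p$ in $C^\infty_{loc}(M\setminus\{p\})$. By \eqref{final}, their tensors $\cB$ tend to zero in $L^2$. Hence $G_p^2g$ is Ricci-flat on $M\setminus\{p\}$, for every $p$.

The rest is a classical argument on conformally related Einstein metrics. Fix $p$, and work on $M'=M\setminus\{p\}$ with the metric $h=G_p^2g$. For $a\in M'$, let $u_a=G_p/G_a$. Both $h$ and $u_a^{-2}h$ are Ricci-flat, so $\nabla^2u_a$ is a multiple of $h$ away from $a$. Taking the divergence shows that the multiple is constant. The singularity of $u_a$ at $a$ is then removable. Since $u_a(a)=0$ and $u_a>0$ elsewhere, the constant is positive, and we rescale $u_a$ so that $\nabla^2u_a=h$.

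Fix $a_0\in M'$. The fields $\nabla u_a-\nabla u_{a_0}$ are parallel. For $a$ near $a_0$, their values at $a_0$ are $-\exp_{a_0}^{-1}(a)$, and these span the tangent space. So $M'$ has a parallel orthonormal frame $e_1,\dots,e_4$, and
$$F=\left(h(\nabla u_{a_0},e_i)\right)_{i=1}^4:M'\to\mr^4$$
is a local isometry. The function $u_a-\frac12|F-F(a)|^2$ has zero Hessian and vanishes to first order at $a$, so it is zero. Thus $F$ is injective, and $F(x)\to\infty$ as $x\to p$. The Weyl tensor of $g$ vanishes, so by Liouville's theorem $F$ extends to a conformal embedding $M\to\ms^4$.

Ma and Qing \cite{MQ} proved that a compact set in a four-manifold is finite if its complement carries, near that set, a complete conformal metric with $R\geq0$ and integrable $Q^-$. Hence $\ms^4\setminus F(M)$ is finite. As $M$ has one end, this set is a single point.\qed

\section{Scalar curvature and Q-curvature integral in higher dimensions}\label{sec:higher}

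\noindent{\bf Proof of Theorem \ref{thm:Rn}:}
As in \cite{CQY} and \cite{Li}, we use spherical means, but we do not use the representation \eqref{normal}. Put $s=\log r$, let $\bar u(s)$ be the mean of $u$ over $\partial B_r(0)$, and let $\psi=\bar u'$. On radial functions,
$$r^n(-\Delta)^{n/2}=\prod_{j=0}^{n/2-1}(4j^2-\partial_s^2).$$
Integrating \eqref{Qflat} over $B_r(0)$, and using $|\ms^{n-1}|\prod_{j=1}^{n/2-1}4j^2=c_n$, we get
\begin{equation}\label{alpha}
\alpha(e^s)=-\prod_{j=1}^{n/2-1}\Big(1-\frac{\partial_s^2}{4j^2}\Big)\psi(s).
\end{equation}
Recall that $R_ge^{2u}=2(n-1)(-\Delta u-\frac{n-2}2|\nabla u|^2)$. Averaging over spheres and using the Cauchy--Schwarz inequality, we obtain for large $s$
\begin{equation}\label{riccati}
-\psi'-(n-2)\psi\Big(1+\frac\psi2\Big)\geq\frac{e^{2s}}{2(n-1)}\,\overline{R_ge^{2u}}\geq0.
\end{equation}
If $\psi<-2$ at some large $s$, then \eqref{riccati} forces $\psi$ to blow up in finite time. Where $\psi>0$, it decays exponentially. Thus
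\begin{equation}\label{psi}
\psi\geq-2\ \text{ for large }s,\qquad\limsup_{s\to\infty}\psi\leq0.
\end{equation}

Convolve \eqref{alpha} with a non-negative mollifier $\theta_\ell$ of width $\ell\geq1$. Since $\psi$ is bounded near $+\infty$, for large $s$ we have
$$|\theta_\ell*\alpha(e^{\cdot})+(\theta_\ell*\bar u)'|\leq C\ell^{-2},\qquad|\theta_\ell*\bar u-\bar u|\leq C\ell.$$
Integrate in $s$ and divide by $s$. Letting $s\to\infty$ and then $\ell\to\infty$ gives
\begin{equation}\label{chain}
\liminf_{r\to\infty}\alpha(r)\leq\liminf_{s\to\infty}\frac{-\bar u(s)}s\leq\limsup_{s\to\infty}\frac{-\bar u(s)}s\leq\limsup_{r\to\infty}\alpha(r).
\end{equation}
Together with \eqref{psi}, this proves (1).

For (2), note that $v=e^{(n-2)u/2}$ is superharmonic near infinity. Let $A_j=\{2^j\leq|x|\leq2^{j+1}\}$. Since $\frac2{n-2}\leq1$, Jensen's inequality and the weak Harnack inequality give, for large $j$,
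$$\frac1{|A_j|}\int_{A_j}e^u\leq\Big(\frac1{|A_j|}\int_{A_j}v\Big)^{\frac2{n-2}}\leq C\inf_{A_j}e^u\leq Ce^{\bar u(j\log2)}.$$
If $g$ is complete, every ray has infinite length, so $\sum_j2^je^{\bar u(j\log2)}=\infty$. Hence $\limsup\bar u(s)/s\geq-1$, and \eqref{chain} gives (2).

In case (3), Jensen's inequality shows that the middle term of \eqref{riccati} is at least $ce^{(2-p)s+2\bar u}$ with $c>0$. Integrate over $[s,s+1]$. As $\psi$ is bounded, we get $(2-p)s+2\bar u(s)\leq C$, and \eqref{chain} gives (3).

If one of $Q^\pm e^{nu}$ is integrable, then $\alpha(r)$ has a limit in $[-\infty,\infty]$. This limit is finite by (1), which proves the last assertion.\qed

\medskip\noindent{\bf Proof of Theorem \ref{thm:example}:}
Identify $\ms^n\setminus\ms^2$ with $\mr^n\setminus\mr^2$, and let $\rho$ be the distance to $\mr^2$. The metric $g_0=\rho^{-2}|dx|^2$ is the product $\mh^3\times\ms^{n-3}$, familiar from \cite{SY}. Its scalar curvature is $R_0=(n-3)(n-4)-6\geq0$.

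Let $\Delta_H$ be the Laplacian of $\mh^3$. By conformal covariance, $P_0=\rho^n(-\Delta)^{n/2}$ commutes with the isometries of $g_0$. On functions defined on $\mh^3$, it is therefore a polynomial in $\Delta_H$. Using $\Delta_H\rho^a=a(a-2)\rho^a$ and $\Delta\rho^a=a(a+n-4)\rho^{a-2}$, we identify this polynomial:
$$P_0=\Delta_H^2\prod_{i=2}^{n/2-1}\left(4i(i-1)-\Delta_H\right).$$
As $\Delta_H\log\rho=-2$, we have $P_0\log\rho=0$. So for a function $u$ on $\mh^3$, the metric $g=e^{2u}g_0$ satisfies
\begin{gather*}
Q_g\ud v_g=P_0u\,\ud v_{g_0},\\
R_ge^{2u}=R_0+2(n-1)\Big(-\Delta_Hu-\frac{n-2}2|\nabla u|^2\Big).
\end{gather*}

Let $r$ be the distance from a point of $\mh^3$. The function $\Phi=r/\sinh r$ satisfies $-\Delta_H\Phi=\Phi$ and has infinite integral. Choose $\epsilon>0$ with $\epsilon\sup r^2\Phi<\frac2{n-2}$. Choose a smooth radial function $f$ with $0\leq f\leq\epsilon\Phi$ and $|\ms^{n-3}|\int_{\mh^3}f=\Lambda$. Using the positive Green's operators of $\mh^3$, define
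$$z=(-\Delta_H)^{-1}\prod_{i=2}^{n/2-1}\left(4i(i-1)-\Delta_H\right)^{-1}f,\qquad u=(-\Delta_H)^{-1}z.$$
By comparison with $\Phi$, these functions are well defined, $0<z\leq\epsilon\Phi$ and $u>0$. Thus $g$ is complete. Since $P_0u=f$, we have $Q_g\geq0$ and $\int Q_g\ud v_g=\Lambda$.

It remains to check that $R_g>0$. The function $z$ is positive, radial and superharmonic, so it is a concave function of the radial harmonic function $G=\coth r-1\in(0,\infty)$. Hence $z/G$ is non-decreasing in $r$. So is $G\sinh^2r=(1-e^{-2r})/2$, and therefore so is $z\sinh^2r$. Consequently
$$|u'(r)|=\frac1{\sinh^2r}\int_0^rz(s)\sinh^2s\,\ud s\leq rz(r).$$
It follows that $|\nabla u|^2\leq\epsilon r^2\Phi z<\frac2{n-2}z$, and so $R_g>0$.\qed

\section{Volume comparison for normal metrics}\label{sec:vol}

The proof below follows the level set method of Talenti \cite{Ta} and of Ding's lemma in \cite{CL}, applied to $-\Delta u$. Riesz's rearrangement inequality handles the non-local term. The last step is the symmetrization underlying the Pohozaev identity of \cite{Xu}.

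\medskip\noindent{\bf Proof of Theorem \ref{thm:Bol}:}
We may assume that the volume is finite. If $R_g\geq0$ near infinity, then $Q^+e^{nu}$ is integrable, so the total Q-curvature is finite by Theorem \ref{thm:Rn}. A metric with finite total Q-curvature and $R_g\geq0$ near infinity is normal (\cite[Theorem 1.4]{CQY}, \cite[Theorem 1.1]{WW}). So it suffices to treat normal metrics.

Put
$$f=\frac{2e^{nu}}{|\ms^n|},\qquad\Lambda=\int_{\mr^n}f\,\ud x,\qquad\ud\mu=\frac{Qe^{nu}}{c_n}\ud y\leq f\,\ud y.$$
We must show that $\Lambda\geq2$. By \eqref{normal},
$$|\nabla u(x)|\leq\int\frac{\ud|\mu|(y)}{|x-y|},\qquad-\Delta u(x)=(n-2)\int\frac{\ud\mu(y)}{|x-y|^2}.$$
Hence $\nabla u$ and $\Delta u$ are integrable on every set of finite measure.

For $t<\sup u$, define $\rho(t)$ by $|\{u>t\}|=|B_{\rho(t)}|$. This function is finite, positive and strictly decreasing. Let $\Psi(t)=\int_{\{u>t\}}(-\Delta u)\ud x$. For $h>0$, integrate by parts against $\min\{(u-t)^+,h\}$ times a standard cutoff at radius $R$. The error is at most $ChR^{-1}\int_{\{u>t\}}|\nabla u|\ud x$, which tends to zero as $R\to\infty$. Thus
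$$\frac1h\int_{\{t<u<t+h\}}|\nabla u|^2\ud x=\frac1h\int_{\mr^n}(-\Delta u)\min\{(u-t)^+,h\}\ud x,$$
and the right side tends to $\Psi(t)$ as $h\to0$. The coarea formula, the isoperimetric inequality and the Cauchy--Schwarz inequality then give
\begin{equation}\label{talenti}
|\partial B_{\rho(t)}|\leq-\rho'(t)\Psi(t)\quad\text{for almost every }t<\sup u.
\end{equation}

Let $f^*$ be the symmetric decreasing rearrangement of $f$, so that $f^*(\rho(t))=2e^{nt}/|\ms^n|$. For $|x|=\rho$, set
$$H(\rho)=\int_{\mr^n}\frac{x\cdot(x-y)}{|x-y|^2}f^*(y)\ud y.$$
We use $\mu\leq f\ud y$, Riesz's rearrangement inequality \cite[Theorem 3.7]{LL} and the divergence theorem, in this order. With $\rho=\rho(t)$, they give
\begin{equation}\label{riesz}
\begin{split}
\Psi(t)&\leq(n-2)\int_{\{u>t\}}\int_{\mr^n}\frac{f(y)}{|x-y|^2}\ud y\ud x\\
&\leq(n-2)\int_{B_\rho}\int_{\mr^n}\frac{f^*(y)}{|x-y|^2}\ud y\ud x=\frac{|\partial B_\rho|H(\rho)}\rho.
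\end{split}
\end{equation}
In particular $H>0$, and $\rho\leq-\rho'H(\rho)$ almost everywhere by \eqref{talenti}. The layer cake formula now yields
\begin{align*}
\Lambda&=\int_{-\infty}^{\sup u}f^*(\rho)|\partial B_\rho|\,\rho\,\ud t\leq\int_{-\infty}^{\sup u}f^*(\rho)|\partial B_\rho|H(\rho)(-\rho')\ud t\\
&\leq\int_{\mr^n}\int_{\mr^n}\frac{x\cdot(x-y)}{|x-y|^2}f^*(x)f^*(y)\ud y\ud x=\frac{\Lambda^2}2.
\end{align*}
The last equality follows by exchanging $x$ and $y$. The double integral converges absolutely, because the mean of $|x|/|x-y|$ over a sphere $\{|x|=\rho\}$ is at most one, by Newton's theorem and H\"older's inequality. Hence $\Lambda\geq2$.

If $Q\not\equiv(n-1)!$, the first inequality in \eqref{riesz} is strict for every $t$, and so $\Lambda>2$. Thus equality forces $Q\equiv(n-1)!$. The normal solutions of \eqref{Qflat} with $Q\equiv(n-1)!$ are exactly the functions $\log\frac{2\lambda}{\lambda^2+|x-x_0|^2}$ (see \cite{Lin}, \cite{WX}, \cite{Xu}), and each of them has volume $|\ms^n|$.\qed

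\begin{thebibliography}{99}
\bibitem{Au} T. Aubin, \'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire, J. Math. Pures Appl. 55 (1976), 269--296.
\bibitem{CQY} S.-Y. A. Chang, J. Qing and P. Yang, On the Chern--Gauss--Bonnet integral for conformal metrics on $\mr^4$, Duke Math. J. 103 (2000), 523--544.
\bibitem{CQY2} S.-Y. A. Chang, J. Qing and P. Yang, Compactification of a class of conformally flat 4-manifold, Invent. Math. 142 (2000), 65--93.
\bibitem{CL} W. Chen and C. Li, Classification of solutions of some nonlinear elliptic equations, Duke Math. J. 63 (1991), 615--622.
\bibitem{CV} S. Cohn-Vossen, K\"urzeste Wege und Totalkr\"ummung auf Fl\"achen, Compositio Math. 2 (1935), 69--133.
\bibitem{Fa} H. Fang, On a conformal Gauss--Bonnet--Chern inequality for LCF manifolds and related topics, Calc. Var. Partial Differential Equations 23 (2005), 469--496.
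\bibitem{GH} M. Ghosh and A. Hyder, Bol's type inequality for singular metrics and its application to prescribing Q-curvature problems, arXiv:2512.24828.
\bibitem{Gu} M. Gursky, The principal eigenvalue of a conformally invariant differential operator, with an application to semilinear elliptic PDE, Comm. Math. Phys. 207 (1999), 131--143.
\bibitem{HY} F. Hang and P. Yang, Sign of Green's function of Paneitz operators and the Q curvature, Int. Math. Res. Not. (2015), 9775--9791.
\bibitem{Hu} A. Huber, On subharmonic functions and differential geometry in the large, Comment. Math. Helv. 32 (1957), 13--72.
\bibitem{JLW} X. Jiang, M. Li and Z. Wang, Bonnet--Myers type theorems for Q-curvature on four-manifolds, arXiv:2607.25343.
\bibitem{Li} M. Li, Conformal metrics with finite total Q-curvature revisited, arXiv:2405.09872.
\bibitem{Li2} M. Li, Fundamental group and Q-curvature on open four-manifolds, arXiv:2611.19234.
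\bibitem{LW} M. Li and J. Wei, Higher order Bol's inequality and its applications, arXiv:2308.11388.
\bibitem{LL} E. Lieb and M. Loss, Analysis, 2nd ed., Amer. Math. Soc., 2001.
\bibitem{Lin} C.-S. Lin, A classification of solutions of a conformally invariant fourth order equation in $\mr^n$, Comment. Math. Helv. 73 (1998), 206--231.
\bibitem{MQ} S. Ma and J. Qing, Linear potentials and applications in conformal geometry, Anal. PDE 18 (2025); see also Theorem 4.5 of their survey arXiv:2512.06188.
\bibitem{NX} C. B. Ndiaye and J. Xiao, An upper bound of the total Q-curvature and its isoperimetric deficit for higher-dimensional conformal Euclidean metrics, arXiv:0712.1754.
\bibitem{SY} R. Schoen and S.-T. Yau, Conformally flat manifolds, Kleinian groups and scalar curvature, Invent. Math. 92 (1988), 47--71.
\bibitem{St} G. Stampacchia, Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus, Ann. Inst. Fourier 15 (1965), 189--258.
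\bibitem{Ta} G. Talenti, Elliptic equations and rearrangements, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 3 (1976), 697--718.
\bibitem{Tang} L. Tang, Finite-point compactification and blow-down limits of conformal four-manifolds, arXiv:2612.36189.
\bibitem{WW} S. Wang and Y. Wang, Integrability of scalar curvature and normal metric on conformally flat manifolds, J. Differential Equations 265 (2018), 1353--1370.
\bibitem{WX} J. Wei and X. Xu, Classification of solutions of higher order conformally invariant equations, Math. Ann. 313 (1999), 207--228.
\bibitem{Xu} X. Xu, Uniqueness and non-existence theorems for conformally invariant equations, J. Funct. Anal. 222 (2005), 1--28.
\end{thebibliography}
\end{document}
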